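\documentclass[12pt,a4paper]{article}
\usepackage{enumerate,amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[section]
\newenvironment{proof}{\par\noindent{\it Proof.}}{ $\square$\par\medskip}

\begin{document}

\title{Nowhere-zero 5-flows on cubic graphs with small oddness or large cyclic connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mazzuoccolo and Steffen verified Tutte's 5-Flow Conjecture for cubic graphs that are cyclically 6-edge-connected and have oddness at most 4. We remove the connectivity assumption: every bridgeless cubic graph with oddness at most 4, or even weak oddness at most 4, has a nowhere-zero 5-flow. We also prove that there is a constant $k_0$ such that every cyclically $k_0$-edge-connected cubic graph has a nowhere-zero 5-flow, whatever its oddness. For graphs of large girth, cyclic 21-edge-connectivity suffices.
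\end{abstract}

\section{Introduction}

A {\it circular nowhere-zero $r$-flow} on a graph $G$ consists of an orientation and real edge values in $[1,r-1]$ such that inflow equals outflow at each vertex. The least such $r$ is the circular flow number $\Phi_c(G)$. If $r$ and all values are integers, we speak of a {\it nowhere-zero $r$-flow}. Such a flow exists if and only if $\Phi_c(G)\le r$ \cite{GTZ}, and if and only if $G$ has a nowhere-zero $\mathbb Z_r$-flow \cite{Tutte}. By Seymour's theorem \cite{Seymour}, $r=6$ is possible for all bridgeless graphs, and Tutte's conjecture asks for one less.

\begin{conjecture}[\cite{Tutte}]\label{5FC}
If $G$ has no bridge, then $G$ admits a nowhere-zero 5-flow.
\end{conjecture}

An edge-cut is {\it cyclic} if both of its sides contain a circuit, and a graph is {\it cyclically $k$-edge-connected} if it has no cyclic cut with fewer than $k$ edges. Kochol \cite{Kochol} reduced Conjecture \ref{5FC} to cyclically 6-edge-connected cubic graphs.

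The {\it oddness} $\omega(G)$ of a bridgeless cubic graph is the least number of odd circuits in any of its 2-factors. An {\it even factor} is a spanning subgraph whose components are circuits and isolated vertices. The {\it weak oddness} $\omega_w(G)$ is the least number of components of odd order in an even factor, see \cite{LM}. Thus $\omega_w(G)\le\omega(G)$, and there are graphs with weak oddness 4 and arbitrarily large oddness \cite{Allie}.

The conjecture holds for cubic graphs with $\omega\le2$ (Jaeger \cite{Jaeger88}), and for cyclically $k$-edge-connected cubic graphs with $k\ge\frac52\omega-3$ (Steffen \cite{Steffen}). Mazzuoccolo and Steffen \cite{MS} proved it for cyclically 6-edge-connected cubic graphs with $\omega\le4$. Our first theorem strengthens theirs. It is not a formal consequence of \cite{Kochol} and \cite{MS}, because Kochol's theorem gives no control of the oddness of the reduced graph.

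\begin{theorem}\label{main1}
Let $G$ be a bridgeless cubic graph. If $\omega_w(G)\le4$, and in particular if $\omega(G)\le4$, then $G$ has a nowhere-zero 5-flow.
\end{theorem}

Our second theorem makes no assumption on the oddness.

\begin{theorem}\label{main2}
For every integer $k\ge5$ and every $\varepsilon>0$ there is $g$ such that every cyclically $k$-edge-connected cubic graph $G$ of girth at least $g$ satisfies $\Phi_c(G)\le\frac{4k}{k-4}+\varepsilon$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}[i)]
\item Every cyclically 21-edge-connected cubic graph of sufficiently large girth has a nowhere-zero 5-flow.
\item For every $\varepsilon>0$ there is $k$ such that $\Phi_c(G)\le4+\varepsilon$ for all cyclically $k$-edge-connected cubic graphs $G$. In particular, there is a constant $k_0$ such that every cyclically $k_0$-edge-connected cubic graph has a nowhere-zero 5-flow.
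\end{enumerate}
\end{corollary}

So the bound $\frac52\omega-3$ of \cite{Steffen} can be replaced by a constant. To our knowledge, no fixed cyclic connectivity was previously known to force a nowhere-zero 5-flow. Part ii) is also an approximate form of the conjecture of Jaeger and Swart \cite{JS} that cyclically 7-edge-connected cubic graphs are 3-edge-colorable, that is, satisfy $\Phi_c\le4$. The constants $g$ and $k_0$ are effective but very large, and we do not estimate them.

The proof of Theorem \ref{main1} combines Kochol's counting method with the crossing cuts of \cite{MS}. The proof of Theorem \ref{main2} uses the theorem of Marcus, Spielman and Srivastava \cite{MSS} and a recent theorem of Jafari \cite{Jafari} on highly edge-connected graphs. Applied directly to cubic graphs, Jafari's method gives Seymour's bound 6.

\section{Balanced valuations and edge-cuts}

Graphs may have parallel edges. For $X\subseteq V=V(G)$, let $\partial X$ be the set of edges between $X$ and $V\setminus X$. The graph $G/X$ arises by identifying $X$ to one vertex and deleting loops. For $w:V\to\mathbb R$ put $w(X)=\sum_{v\in X}w(v)$ and $\|w\|_1=\sum_v|w(v)|$. We call $w$ {\it $\alpha$-balanced} if $|w(X)|\le\alpha|\partial X|$ for all $X\subseteq V$. This implies $w(V)=0$.

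For a real function $f$ on the arbitrarily oriented edges, let $\delta f(v)$ be the net outflow at $v$. If $|f|\le\alpha$, then $\delta f$ is $\alpha$-balanced. We use Jaeger's theorem on balanced valuations in the following form.

\begin{theorem}[\cite{Jaeger75}]\label{bal}
Let $G$ be cubic and $0<\alpha<1$. If some $\sigma:V\to\{\pm1\}$ is $\alpha$-balanced, then $\Phi_c(G)\le2/(1-\alpha)$. For $\alpha=\frac35$, the graph $G$ has a nowhere-zero 5-flow.
\end{theorem}

If $G$ is cubic and $G[X]$ is a forest with $c$ components, then
\begin{equation}\label{forest}
|\partial X|=|X|+2c.
\end{equation}

\begin{lemma}\label{girth}
Let $k\ge2$. A cyclically $k$-edge-connected cubic graph of girth $g<k$ has a nowhere-zero 4-flow.
\end{lemma}
\begin{proof}
The vertices outside a shortest circuit induce a forest, so $|V|\le2g-2$ by (\ref{forest}). The Moore bound then gives $g\le4$ and $|V|\le6$. Bridgeless cubic graphs of this order are 3-edge-colorable.
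\end{proof}

Corollary \ref{cor} follows from Theorem \ref{main2}: use $\frac{84}{17}<5$ for i), and Lemma \ref{girth} for ii).

\subsection{Flows across small cuts}

Let $V=A\cup B$ be a partition with $\partial A=\{e_1,\dots,e_m\}$, directed from $A$ to $B$. Consider the vectors $x\in(\mathbb Z_5\setminus\{0\})^m$ with sum zero. Let $N_A(x)$ count the nowhere-zero $\mathbb Z_5$-flows on $G/B$ that have value $x_i$ on $e_i$ for all $i$, and define $N_B(x)$ with $G/A$. Let $[ij]$ be the indicator function of $x_i+x_j=0$. The method of the next lemma is due to Kochol \cite{Kochol}. We prove the precise form that we need.

\begin{lemma}\label{count}
Let $m\le5$. Suppose that $G/A$ and $G/B$ have nowhere-zero 5-flows and $G$ has none. Then $m\ge4$, and after renumbering the edges and possibly exchanging $A$ and $B$,
\begin{enumerate}[i)]
\item $N_A(x)=0$ whenever $x_1+x_2=0$;
\item $N_B(x)=0$ whenever $x_1+x_2\ne0$ and $x_3+x_4\ne0$.
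\end{enumerate}
\end{lemma}
\begin{proof}
The functions $N_A$ and $N_B$ are nonnegative, neither is identically zero, and $N_AN_B=0$. For $S\subseteq E(G[A])$, count the extensions of $x$ to a flow on $G/B$ that vanishes on $E(G[A])\setminus S$, with zeros allowed on $S$. Their number is independent of $x$ if $x$ sums to zero at every component of $(A,S)$, and it is zero otherwise. No $x_i$ is zero and $m\le5$. So by inclusion and exclusion, each $N\in\{N_A,N_B\}$ has the form
\[ N=w_0+\sum_{i<j}w_{ij}[ij], \]
and is constant if $m\le3$. Hence $m\ge4$.

It suffices to show that, up to symmetry, $N_B=\alpha[12]+\beta[34]$ with $\alpha\ne0$, where $\beta=0$ if $m=4$. Indeed, ii) is then clear, and i) follows since $[12][34]=0$ for $m=5$.

Let $m=4$. We can write $N=w_0+w_2[12]+w_3[13]+w_4[14]$. The vectors $(1,1,1,2)$, $(1,4,2,3)$, $(1,4,4,1)$ and their permutations give the values $w_0$, $w_0+w_i$ and $w_0+w_i+w_j$ for $i\ne j$. One of the two functions has at least two of the three values $w_0+w_i$ equal to zero, say $N_B$ for $i=3,4$. Its nonnegative values $w_0$ and $w_0+w_3+w_4$ then sum to zero. Thus $N_B=w_2[12]$.

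Let $m=5$. The vector $(1,1,1,1,1)$ gives the value $w_0$. The permutations of $(2,3,3,1,1)$ and $(4,1,1,1,3)$ give the values
\[ N(i;J)=w_0+\sum_{j\in J}w_{ij}\qquad(i\notin J,\ |J|\in\{2,3\}). \]
Fix $i$, and view the 2-sets $J$ as the edges of a $K_4$. The sum $N(i;J)+N(i;J')$ is the same for all three pairs of disjoint edges $J,J'$. If it is positive for both functions, then each function vanishes on exactly one edge of each pair. The two zero sets are then a triangle and the complementary star. So in every case one of the functions vanishes on a triangle $jk,jl,kl$. For this function,
\[ 0=N(i;jk)+N(i;jl)+N(i;kl)=w_0+2N(i;jkl), \]
which gives $w_0=0$ and then $w_{ij}=w_{ik}=w_{il}=0$.

Let $\Gamma_A$ and $\Gamma_B$ be the graphs on $\{1,\dots,5\}$ formed by the pairs with nonzero coefficient in $N_A$ and $N_B$. We have shown that, for each $i$, one of the functions has $w_0=0$ and degree at most 1 at $i$. If one function has $w_0\ne0$, then the other has $w_0=0$ and its graph is a matching, as required.

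So let $w_0=0$ for both. Suppose that some $i$ is isolated in neither graph. We may assume that $i$ has a unique neighbor $n$ in $\Gamma_B$. Then $N_B(i;J)\ne0$, and so $N_A(i;J)=0$, whenever $n\in J$. Comparing $|J|=2$ with $|J|=3$ shows that $i$ is isolated in $\Gamma_A$, a contradiction. Therefore one of the graphs has at most two non-isolated vertices, and so it has a single edge.
\end{proof}

\subsection{Prescribed boundaries and transversals}

The results of this subsection are used only in Section \ref{sec4}. The first is due to Jafari \cite{Jafari}, who builds on a method of Alon, Buci\'c and Davies. For completeness we include the short proof given by Naserasr \cite{Naserasr}.

\begin{theorem}[\cite{Jafari,Naserasr}]\label{modular}
Let $J$ be a $2k$-edge-connected graph, and let $\beta:V(J)\to\mathbb R$ have sum in $2\mathbb Z$. Then there is $f$ with $|f|\le1/k$ and $\delta f(v)-\beta(v)\in2\mathbb Z$ for all $v$.
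\end{theorem}
\begin{proof}
Let $\eta>0$. For $t\in[0,\infty)^{E}$ consider $\log\sum_T\exp(-t(T))+(\frac1k+\eta)t(E)$, where $T$ runs over the spanning trees. Since $J$ has $k$ edge-disjoint spanning trees, this function is at least $\eta t(E)$, so it attains a minimum. Put $c_e=\exp(-t_e)$ there. The partial derivatives are nonnegative, so the random spanning tree with weights $c$ contains $e$ with probability $p_e\le\frac1k+\eta$.

Among all $f$ that satisfy the congruences, choose one of least energy $\sum f(e)^2/c_e$. It is orthogonal to all circulations in the associated inner product. Hence its inner product with the unit electrical current $i_e$ between the ends of $e$ is $f(e)/c_e$. By Kirchhoff's formula \cite{LP}, $i_e$ has energy $p_e/c_e$. Comparing $f$ with $f\pm2i_e$ gives $|f(e)|\le p_e$. Let $\eta\to0$ and take a convergent subsequence.
\end{proof}

To {\it split off} two edges $vx,vy$ is to replace them by an edge $xy$.

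\begin{theorem}[\cite{Lovasz}]\label{split}
In a graph with all degrees even, the edges at any vertex can be split off in pairs without changing the local edge-connectivity between any two other vertices.
\end{theorem}

\begin{theorem}[\cite{Haxell}]\label{haxell}
If the vertices of a graph of maximum degree at most $\Delta$, where $\Delta\ge1$, are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.
\end{theorem}

\begin{theorem}[\cite{MSS}]\label{mss}
Let $v_1,\dots,v_m$ be independent, finitely supported random vectors with $\sum\mathbb E\,v_iv_i^*=I$ and $\mathbb E\|v_i\|^2\le\epsilon$ for all $i$. Then $\|\sum v_iv_i^*\|\le(1+\sqrt\epsilon)^2$ with positive probability.
\end{theorem}

We use a known consequence, compare \cite{BL}.

\begin{lemma}\label{select}
Let finitely many vectors $w_i$ satisfy $\|w_i\|^2\le1/n$ and $\sum\langle w_i,x\rangle^2\le\|x\|^2$ for all $x$. If they are partitioned into classes of size $n$, then we can select one from each class so that the selected vectors satisfy $\sum\langle w_i,x\rangle^2\le\frac4n\|x\|^2$ for all $x$.
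\end{lemma}
\begin{proof}
From each class take $\sqrt n\,w_i$ with $i$ uniformly random. Add deterministic vectors of norm at most 1 to make the sum of the expectations equal to $I$, and apply Theorem \ref{mss} with $\epsilon=1$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

We work in a class of graphs that need not be cubic.

\begin{definition}
Let $\varphi:E(G)\to\mathbb Z_2^2\setminus\{0\}$ be a labeling. The \textbf{defect} of a vertex $v$ is the sum of the labels on $\partial\{v\}$, and $v$ is \textbf{defective} if this sum is nonzero. The graph $G$ is \textbf{admissible} if it has a labeling with at most four defective vertices, all with the same defect $a\neq0$.
\end{definition}

The defects sum to zero. So ``at most five'' gives the same definition, and any labeling with at most two defective vertices qualifies.

\begin{lemma}\label{adm}
A bridgeless cubic graph is admissible if and only if $\omega_w\le4$.
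\end{lemma}
\begin{proof}
Let $F$ be an even factor and $M$ a maximum matching of $F$. Label the edges outside $F$ with $a$, and use the other two labels for $M$ and $E(F)\setminus M$. The defective vertices are those missed by $M$, one in each odd component, and they have defect $a$.

Conversely, in a labeling as in the definition, the edges not labeled $a$ form an even factor. An odd component is left by an odd number of edges, all labeled $a$, so it contains a defective vertex.
\end{proof}

We prove that every bridgeless admissible graph has a nowhere-zero 5-flow. Let $G$ be a counterexample with the fewest edges and no isolated vertices, and fix $\varphi$ and $a$. Clearly $G$ is connected and loopless. Every $G/X$ is bridgeless and admissible, so it has a nowhere-zero 5-flow if $X$ spans an edge.

\subsection{Reduction of small edge-cuts}

\begin{claim}\label{cubic}
$G$ is simple and cubic, and every nonempty cut with at most three edges has a single vertex as one side.
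\end{claim}
\begin{proof}
A nowhere-zero $\mathbb Z_5$-flow on $G/\{u,v\}$ extends to $G$ if $u$ and $v$ are joined by parallel edges, or if they are adjacent and $v$ has degree 2. So $G$ is simple and has minimum degree at least 3. By Lemma \ref{count}, one side of a nonempty cut with at most three edges spans no edge. This side is a single vertex of degree 3.

Suppose that $v$ has degree at least 4. Split off two edges $vx,vy$ with the same label, and give that label to $xy$. The new graph is admissible. A bridge in it would come from a 3-edge-cut of $G$ that separates $v$ from $x$ and $y$, and there is no such cut. So the new graph has a nowhere-zero 5-flow, and hence so does $G$.
\end{proof}

\begin{claim}\label{six}
$G$ is cyclically 6-edge-connected and has girth at least 6.
\end{claim}
\begin{proof}
Suppose that a smallest cyclic cut has $m\le5$ edges, and let $A,B$ be its sides. It is a matching by minimality, and both sides are connected by Claim \ref{cubic}. Choose the notation as in Lemma \ref{count}.

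Let $G_1$ arise from $G/B$ by splitting off $e_1,e_2$ at the contracted vertex. Let $G_2$ arise from $G$ by replacing $G[A]$ with a path on $m-2$ vertices. We attach $e_1,e_2$ to its first vertex, $e_3,e_4$ to its last vertex, and $e_5$, if present, to its middle vertex. Both graphs have fewer edges than $G$, and by Lemma \ref{count} neither has a nowhere-zero 5-flow.

A bridge of $G_1$ would give a set $X\subseteq A$ with $|\partial X|=3$ that contains the two distinct ends of $e_1,e_2$ in $A$. This contradicts Claim \ref{cubic}. In $G_2$, the edges of the new path lie on circuits because $G[B]$ is connected, and contracting them gives $G/A$. So both graphs are bridgeless. We obtain a contradiction by showing that one of them is admissible.

Label the new edge of $G_1$ with $\varphi(e_1)$. If $\varphi(e_1)=\varphi(e_2)$, the defects are those of $G/B$. If $A$ has no defective vertex, then $G_1$ has at most two. In both cases $G_1$ is admissible.

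Otherwise $\varphi(e_1)\ne\varphi(e_2)$, and $B$ has at most three defective vertices. Label the first edge of the path in $G_2$ with $\varphi(e_1)+\varphi(e_2)$. If $m=5$, label the second edge with $\varphi(e_3)+\varphi(e_4)$ if this is nonzero, and with $a$ otherwise. The first vertex of the path is not defective. All vertices except possibly the second vertex of the path have defect in $\{0,a\}$, and hence so does that vertex. At most five vertices are defective, so $G_2$ is admissible.

The statement on the girth follows from Lemma \ref{girth}.
\end{proof}

\subsection{Choice of an even factor}

By Lemma \ref{adm}, $G$ has an even factor $F$ with at most four odd components. Choose it with as few isolated vertices as possible.

\begin{claim}
$F$ has at most one isolated vertex.
\end{claim}
\begin{proof}
Let $H$ consist of a maximum matching of $F$ and all edges outside $F$. Then $H$ has at most four vertices of odd degree, and its vertices of degree 3 are the isolated vertices of $F$.

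Suppose that a circuit $C$ of $H$ contains a vertex $u$ of degree 3. The symmetric difference $F'$ of $F$ and $C$ is an even factor, and all edges outside $F'$ lie in $H$. Each odd component of $F'$ is left by an odd number of edges, all in $H$, so it contains a vertex of odd degree in $H$. Thus $F'$ has at most four odd components. Its isolated vertices have degree 3 in $H$, and $u$ is not one of them. This contradicts the choice of $F$.

Hence a component of $H$ with $j\ge1$ vertices of degree 3 is a tree. It has $2j+2$ vertices of odd degree, and the claim follows.
\end{proof}

Let $u$ denote the isolated vertex, if there is one. On each odd circuit $C_i$ of $F$ choose consecutive vertices $x_i,z_i,y_i$, none of them adjacent to $u$. If $u$ has a neighbor on $C_i$, the next three vertices will do, since the girth is at least 6.

Replace $u$, if it exists, by a triangle, and choose any of its vertices as a further $z_i$. We obtain a 3-edge-connected cubic graph $G^*$ without a nowhere-zero 5-flow, and a 2-factor $F^*$. The set $Z$ of the $z_i$ has one vertex on each odd circuit of $F^*$.

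\subsection{Crossing 6-edge-cuts}

This step adapts the argument of \cite{MS}. Give color 1 to the edges outside $F^*$, color 2 to a perfect matching of $F^*-Z$, and color 3 to the remaining edges. The edges of colors 1 and 2 form a spanning subgraph $H$. It consists of even circuits and of paths of odd length whose ends are the vertices of $Z$.

Let $\sigma:V(G^*)\to\{\pm1\}$ be any proper 2-coloring of $H$. Its sum is zero, so by Theorem \ref{bal} there is $X$ with $\sigma(X)>\frac35|\partial X|$.

\begin{claim}\label{badcut}
$|Z|=4$, the set $X\cap Z$ consists of the two positive vertices of $Z$, and $\partial X$ consists of four edges of color 1 and two edges of color 2.
\end{claim}
\begin{proof}
Put $m=|\partial X|\ge3$, $s=\sigma(X)$ and $q=\sigma(X\cap Z)\le2$. Let $c_i$ count the edges of color $i$ in $\partial X$. Then $s\le c_1$ and $s\le c_2+q$. Also $s\equiv|X|\equiv m\pmod2$. Hence
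\[ \frac{3m+2}5\le s\le\frac{m+q}2, \]
and so $m\le5q-4$. Thus $q=2$ and $m\le6$. For $m=3,4,5$ there is no integer $s\equiv m\pmod 2$ in this range. So $m=6$, $s=4$, $c_1=4$ and $c_2=2$.
\end{proof}

Let the paths of $H$ have ends $z_1,z_2$ and $z_3,z_4$. Their signs can be chosen independently. So there are sets $X,X'$ as in Claim \ref{badcut} with $X\cap Z=\{z_1,z_3\}$ and $X'\cap Z=\{z_1,z_4\}$. Put
\[ U_1=X\cap X',\quad U_2=V(G^*)\setminus(X\cup X'),\quad U_3=X\setminus X',\quad U_4=X'\setminus X. \]
All edges of $\partial U_i$ lie in $H$, and $z_i$ is the only vertex of $U_i$ with odd degree in $H$. Hence $|\partial U_i|$ is odd. Both $|\partial U_1|+|\partial U_2|$ and $|\partial U_3|+|\partial U_4|$ are at most $|\partial X|+|\partial X'|=12$. So there are $i\in\{1,2\}$ and $j\in\{3,4\}$ with $|\partial U_i|,|\partial U_j|\le5$. The cut $\partial(U_i\cup U_j)$ equals $\partial X$ or $\partial X'$.

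No edge of color 3 leaves any of the four sets. In particular the triangle lies within one of them, and from now on we regard them as subsets of $V(G)$. Each $U_l$ that avoids $u$ contains $x_l,z_l,y_l$. So $V(G)\setminus U_i$ has at least seven vertices, and it contains a circuit by (\ref{forest}). By Claim \ref{six} and (\ref{forest}), $G[U_i]$ is a single vertex or a path on three vertices. The same holds for $G[U_j]$.

If neither set contains $u$, they are the paths $x_iz_iy_i$ and $x_jz_jy_j$ on different circuits of $F$. Then four edges of color 2 leave $U_i\cup U_j$, contrary to Claim \ref{badcut}.

So by symmetry $u\in U_i$ and $U_j=\{x_j,z_j,y_j\}$. Recall that $u$ has no neighbor in $U_j$. If $U_i=\{u\}$, then $|\partial(U_i\cup U_j)|=8$, which is impossible. Otherwise the other two vertices of $U_i$ are joined by an edge of color 3, so $u$ is an end of the path $G[U_i]$. Since $|\partial(U_i\cup U_j)|=6$, two edges join $U_i$ to $U_j$. Therefore $G[U_i\cup U_j]$ contains a circuit. This circuit avoids $u$, so it has length at most 5. This contradicts Claim \ref{six} and proves Theorem \ref{main1}.

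\section{Proof of Theorem \ref{main2}}\label{sec4}

We construct signs $\sigma$ that are $\frac12$-balanced up to a pointwise small error $\nu$. At many places, the total error can be changed by $\pm2$. We then select places whose neighborhoods are rarely split by the relevant cuts, so that they behave like single vertices of large degree. Theorem \ref{modular} tells us which changes to make.

Let $B_r(z)$ be the set of vertices at distance at most $r$ from $z$. In a cubic graph $|B_r(z)|<3\cdot2^r$. An {\it $(r,\Lambda)$-net} is a set $Y$ of vertices with pairwise distances greater than $2r$, such that every vertex is within distance $\Lambda$ of $Y$.

\subsection{Adjustable valuations}

\begin{lemma}\label{local}
Let $0<\gamma<1$, and let $d$ be a sufficiently large integer in terms of $\gamma$. For all $\theta>0$ and $r\ge d$ there are $\Lambda$ and $g$ such that every bridgeless cubic graph of girth at least $g$ has an $(r,\Lambda)$-net $Y$ and functions $\nu_0,b:V\to\mathbb R$ with the following properties.
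\begin{enumerate}[i)]
\item $b$ is supported on $Y$, $0\le b\le\theta$, $b(V)\in2\mathbb Z$, and $\nu_0-b$ is $\gamma$-balanced.
\item For every $m:Y\to\{-2,0,2\}$ there are $\sigma:V\to\{\pm1\}$ and functions $\nu_z$ supported on $B_d(z)$, with $\nu_z(V)=m(z)$ and $\|\nu_z\|_1=|m(z)|$, such that $\nu=\nu_0+\sum_{z\in Y}\nu_z$ satisfies $|\nu|\le\gamma$ and $\sigma-\nu$ is $\frac12$-balanced.
\end{enumerate}
\end{lemma}

To prove the lemma, choose an integer $R$ with $2^{-R}\le\gamma$, and let $d\ge2R+14$. Choose $R_1>R$ with $2^{-R_1}\le\theta$. Let $\lambda$ be a large integer in terms of $R,R_1,r$, and put
\[ \Delta=6\lambda4^{R_1},\qquad\Lambda=2\lambda,\qquad g=100\lambda\Delta^2. \]

Let $F$ be a 2-factor with oriented circuits. Partition the vertices of each circuit into paths with between $\lambda$ and $2\lambda$ vertices, called {\it blocks}. Group the blocks of each circuit into runs of between $2\Delta^2$ and $4\Delta^2$ consecutive blocks. Two blocks, possibly equal, are {\it close} if their distance in $G$ is at most $2R_1$. Each block is close to at most $\Delta$ blocks. Apply Theorem \ref{haxell} to the graph in which two blocks are adjacent if some block is close to both. We obtain one block in each run, called a {\it window}, such that
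\begin{equation}\label{close}
\mbox{every block is close to at most one window.}
\end{equation}
Deleting the edge of $F$ that enters each window cuts $F$ into paths, called {\it segments}. Each consists of at most $8\Delta^2$ blocks.

Let $u^*$ be the neighbor of $u$ along the edge outside $F$. Put $L_0(v)=\{v\}$, and let $L_{j+1}(v)$ consist of the $F$-neighbors of the vertices $u^*$ with $u\in L_j(v)$. For $u\in L_j(v)$ and $j<R$, the path formed by $u^*$ and its two $F$-neighbors is a {\it triple} of $v$. The {\it fan} of $v$ is the union of its $2^R-1$ triples, and it lies in $B_{2R}(v)$.

By the girth, $|L_j(v)|=2^j$ for $j\le R_1$, and the triples of the vertices of a block $Q$ are disjoint from each other and from $Q$. No segment meets two of these triples. Otherwise two vertices would be joined both by a path in the segment and by a short path using an edge outside $F$, giving a circuit shorter than $g$.

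A {\it site} is a directed subpath $v_1\dots v_{15}$ of a block such that the fans of its vertices meet no window. Given signs on $V$, a site is {\it good} if all triples of $v_1,\dots,v_9$ have signs $(+,-,+)$ and all triples of $v_{10},\dots,v_{15}$ have signs $(-,+,-)$.

\begin{claim}\label{goodsites}
There is $\sigma_1:V\to\{\pm1\}$, alternating along every segment, such that every block contains $6\cdot4^r$ disjoint good sites.
\end{claim}
\begin{proof}
Let $Q$ be a block. By (\ref{close}), at most one window $W$ meets the fans of its vertices, and $W\ne Q$. Consider the vertices of $Q$ within distance $2R$ of $W$. The union of $Q$, $W$ and shortest paths from these vertices to $W$ is a tree, by the girth. So these vertices lie on a subpath of $Q$ with at most $4R+1$ vertices. For large $\lambda$ we can therefore fix at least $\lambda/16$ disjoint sites in $Q$.

Give each segment one of its two alternating sign patterns, uniformly and independently. Each triple of the fixed sites lies in a segment, and different triples lie in different segments. So these sites are good independently, each with probability $p=2^{-15(2^R-1)}$. For large $\lambda$, Chernoff's bound shows that fewer than $6\cdot4^r$ of them are good with probability at most $\exp(-p\lambda/128)$.

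This event is determined by the segments that contain a block close to $Q$. So it is mutually independent of all but at most $8\Delta^4=O(\lambda^4)$ of the events for other blocks. For large $\lambda$ the Lov\'asz Local Lemma \cite{AS} applies.
\end{proof}

By Theorem \ref{haxell}, we can choose one good site in each block so that their first vertices have pairwise distances greater than $2r$. These first vertices form an $(r,\Lambda)$-net $Y$. The site starting at $z\in Y$ and the fans of its vertices lie in $B_d(z)$, and these balls are pairwise disjoint.

Call an edge of $F$ a {\it break} if its ends have equal signs. Given $m$, we obtain $\sigma$ from $\sigma_1$ as follows.
\begin{itemize}
\item Suppose that the edge entering a window is a break. In the chosen site of this window take $i\in\{1,2\}$ with $\sigma_1(v_i)=-1$, and reverse all signs from the start of the window up to $v_i$. This moves the break to $v_iv_{i+1}$, with both ends positive. Let $D_0$ be the set of ends of all these new breaks. It does not depend on $m$.
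\item If $m(z)=2$, the part $v_4\dots v_9$ of the site at $z$ contains five consecutive signs $(+,-,+,-,+)$. Change them to $(+,+,-,+,+)$. If $m(z)=-2$, do the same with opposite signs in $v_{10}\dots v_{15}$. Let $D_z$ consist of the four ends of the two new breaks. Put $D_z=\emptyset$ if $m(z)=0$.
\end{itemize}
The breaks of $\sigma$ form a matching with vertex set $D=D_0\cup\bigcup_zD_z$. No sign has changed in a fan belonging to a chosen site. So every triple of $v\in D$ has signs $(\sigma(v),-\sigma(v),\sigma(v))$. Define
\[ \nu_0=2^{-R-1}\sum_{v\in D_0}\mathbf 1_{L_R(v)},\qquad \nu_z=2^{-R-1}\sum_{v\in D_z}\sigma(v)\mathbf 1_{L_R(v)}. \]

\begin{claim}
Property ii) holds.
\end{claim}
\begin{proof}
The fans of the vertices of $D$ are pairwise disjoint. This gives the assertions on $\nu_z$ and $|\nu|$.

Send $\frac12$ along each edge of $F$ that is not a break, from its positive end to its negative end. The net outflow is $\sigma(v)$ at $v\notin D$ and $\sigma(v)/2$ at $v\in D$. In addition, for $v\in D$, $j<R$ and $u\in L_j(v)$, send $\sigma(v)2^{-j-1}$ from $u$ to $u^*$, and send half of this amount on to each $F$-neighbor of $u^*$. On the edges of a triple, this additional flow is opposite to the first one. So the total $f$ satisfies $|f|\le\frac12$ and $\delta f=\sigma-\nu$.
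\end{proof}

\begin{claim}
There is $b$ with property i).
\end{claim}
\begin{proof}
For $v\in D_0$, continue the same halving to move the mass of $\nu_0$ from $L_R(v)$ to $L_{R_1}(v)$. The trees used for different $v$ are disjoint, by the girth for one window and by (\ref{close}) for different windows. So each edge carries at most $2^{-R-1}$.

By (\ref{close}), a block receives mass from at most one window. By the girth it does so in at most two vertices, the $F$-neighbors of a single $u^*$. Hence it receives at most $2^{-R_1}\le\theta$. Move this mass along the block to its vertex in $Y$, and call the result $b$. In total each edge carries at most $2^{-R-1}+2^{-R_1}\le\gamma$.

Finally, taking $m=0$ in ii) gives $b(V)=\nu_0(V)=\sigma(V)$, which is even because $|V|$ is even.
\end{proof}

This proves Lemma \ref{local}.

\subsection{Balls that are rarely split}

A set $X$ {\it splits} a ball if the ball meets both $X$ and $V\setminus X$. The idea of using Theorem \ref{mss} and effective resistances to find sets that are thin in every cut comes from work on thin spanning trees \cite{HO}. In our graphs no edge has small resistance, so we first subtract the contribution of the surrounding tree, which is close to $\frac23$.

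\begin{lemma}\label{thin}
Let $0<\gamma<1$ and $d\ge1$. There are $\theta>0$ and $r\ge d$ such that the following holds for every $\Lambda$. Let $G$ be a connected cubic graph whose girth is sufficiently large in terms of $\gamma,d,\Lambda$. Let $Y$ be an $(r,\Lambda)$-net, and let $b:V\to[0,\theta]$ be supported on $Y$. Then there are a nonempty set $Z\subseteq Y$ and $b':V\to[0,1]$ supported on $Z$ such that
\begin{enumerate}[i)]
\item $b-b'$ is $\gamma$-balanced;
\item if $\partial X$ is a matching, then $X$ splits at most $\gamma|\partial X|$ of the balls $B_d(z)$, $z\in Z$.
\end{enumerate}
\end{lemma}

For the proof, put
\[ K=\lceil2/\gamma\rceil,\quad t=d+2K,\quad q=3(2^{t+1}-1),\quad n=\lceil128q(t+1)^2/\gamma\rceil. \]
Let $\eta=1/(2n)$, choose an integer $s$ with $2^{-s}\le\eta$, and put
\[ r=t+1+s,\qquad\theta=\frac{\gamma}{3+2n+6n^q}. \]
None of these numbers depends on $\Lambda$. For $z\in Y$, the ball $B_r(z)$ induces a tree, which we root at $z$. Let $E_z=\{e_{z,1},\dots,e_{z,q}\}$ be the set of edges inside $B_{t+1}(z)$.

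Give $\mathbb R^{E}$ the standard inner product, and write $\nabla\psi(uv)=\psi(u)-\psi(v)$ for an oriented edge $uv$. Let $\Pi$ be the orthogonal projection onto the space of all $\nabla\psi$. Let $\Pi_z$ be the orthogonal projection onto the subspace of those with $\psi$ supported on $B_{r-1}(z)$. The number $\rho(e)=\|\Pi\mathbf 1_e\|^2$ is the effective resistance of $e$. By Kirchhoff's formula \cite{LP}, it is the probability that a uniform spanning tree contains $e$. Hence, for all $X\subseteq V$,
\begin{equation}\label{foster}
\sum_{e\in E(G[X])}\rho(e)\le|X|.
\end{equation}

For $e=uv$ and $j\ge1$, let $\psi$ have value $\pm2^{-i}$ at distance $i<j$ from $\{u,v\}$, positive on the side of $u$ and negative on the side of $v$, and value zero elsewhere. If the girth is large in terms of $j$, then $\nabla\psi(e)=2$ and $\|\nabla\psi\|^2=6+2^{2-j}$. So the projection of $\mathbf 1_e$ onto $\nabla\psi$ has squared norm at least $\frac23-2^{-j}$. Taking first $j=s$, and then $j$ large, we obtain
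\begin{equation}\label{lower}
\|\Pi_z\mathbf 1_e\|^2\ge\tfrac23-\eta\quad(e\in E_z),\qquad \rho(e)\ge\tfrac23-\zeta\quad(e\in E),
\end{equation}
where $\zeta=\eta/(9\cdot2^\Lambda)$. Let $Y_0$ be the set of $z\in Y$ such that $\rho(e)\le\frac23+\eta$ for all $e\in E_z$.

\begin{claim}\label{hall}
$|Y\cap X|\le2|Y_0\cap X|+(3+2n)|\partial X|$ for all $X\subseteq V$.
\end{claim}
\begin{proof}
Each vertex of $X$ is within distance $\Lambda$ of $Y\cap X$ or of the end in $X$ of an edge of $\partial X$. So $|X|\le3\cdot2^\Lambda(|Y\cap X|+|\partial X|)$. With (\ref{foster}) and $3|X|=2|E(G[X])|+|\partial X|$, this gives
\[ \sum_{e\in E(G[X])}\bigl(\rho(e)-\tfrac23+\zeta\bigr)\le\tfrac13|\partial X|+\tfrac32\zeta|X|\le\tfrac13|\partial X|+\tfrac\eta2\bigl(|Y\cap X|+|\partial X|\bigr). \]
The terms on the left are nonnegative by (\ref{lower}). For $z\in(Y\setminus Y_0)\cap X$, the set $E_z$ either meets $\partial X$ or contributes a term greater than $\eta$. The sets $E_z$ are disjoint. Thus
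\[ |Y\cap X|-|Y_0\cap X|\le|\partial X|+\tfrac1{3\eta}|\partial X|+\tfrac12\bigl(|Y\cap X|+|\partial X|\bigr), \]
and the claim follows.
\end{proof}

Taking $X=V$ gives $|Y_0|\ge|V|/(6\cdot2^\Lambda)$, which is at least $n^q$ for large girth. Partition $V$ into connected {\it parts}, each with between $n^q$ and $3n^q$ vertices of $Y_0$. To do so, root a spanning tree at a leaf. Repeatedly remove a lowest vertex whose subtree has at least $n^q$ vertices of $Y_0$, together with that subtree. Every vertex has at most two children, so the removed set has fewer than $2n^q$ vertices of $Y_0$. Add the final remainder to the last set removed.

For $z\in Y_0$ put $w_{z,i}=(\Pi-\Pi_z)\mathbf 1_{e_{z,i}}$.

\begin{claim}\label{spectral}
There is $Z\subseteq Y_0$ with exactly one vertex in each part such that, for all $x\in\mathbb R^E$,
\[ \sum_{z\in Z}\sum_{i=1}^q\langle w_{z,i},x\rangle^2\le\frac{4q}n\|x\|^2. \]
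\end{claim}
\begin{proof}
By (\ref{lower}), $\|w_{z,i}\|^2=\rho(e_{z,i})-\|\Pi_z\mathbf 1_{e_{z,i}}\|^2\le2\eta=1/n$. Moreover,
\[ \langle w_{z,i},x\rangle=\langle(I-\Pi_z)\mathbf 1_{e_{z,i}},\Pi x\rangle. \]
For fixed $i$, the vectors $(I-\Pi_z)\mathbf 1_{e_{z,i}}$ have norm at most 1 and are supported inside the disjoint balls $B_r(z)$. So $\sum_z\langle w_{z,i},x\rangle^2\le\|x\|^2$.

Start with $n^q$ vertices of $Y_0$ in each part. For $i=1,\dots,q$, divide the remaining vertices of each part into classes of size $n$. Keep one vertex from each class, by applying Lemma \ref{select} to the vectors $w_{z,i}$. The bound $\frac4n\|x\|^2$ obtained in step $i$ persists for subsets. After $q$ steps, one vertex remains in each part.
\end{proof}

\begin{claim}
There is $b'$ with property i).
\end{claim}
\begin{proof}
By Claim \ref{hall}, $b(X)\le2\theta|Y_0\cap X|+(3+2n)\theta|\partial X|$ for all $X$. By the max-flow min-cut theorem, all the mass of $b$ can be moved to $Y_0$ so that each vertex ends with at most $2\theta$ and each edge carries at most $(3+2n)\theta$. Each part then holds at most $6n^q\theta\le1$. Move this mass within the part to its vertex in $Z$, and call the result $b'$. In total each edge carries at most $(3+2n+6n^q)\theta=\gamma$.
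\end{proof}

\begin{claim}\label{detect}
Let $\partial X$ be a matching and $z\in Z$. If $X$ splits $B_d(z)$ and fewer than $K$ edges of $\partial X$ lie inside $B_r(z)$, then $|\langle w_{z,i},\nabla\mathbf 1_X\rangle|\ge\frac1{4(t+1)}$ for some $i$.
\end{claim}
\begin{proof}
We have $(\Pi-\Pi_z)\nabla\mathbf 1_X=\nabla h$, where $h$ agrees with $\mathbf 1_X$ outside $B_{r-1}(z)$. Since $\nabla h$ is orthogonal to the range of $\Pi_z$, the function $h$ is harmonic on $B_{r-1}(z)$. So $0\le h\le1$. Also $\langle w_{z,i},\nabla\mathbf 1_X\rangle=\nabla h(e_{z,i})$.

Let $a_j$ count the vertices of $X$ at depth $j$ in the tree $B_r(z)$. As $\partial X$ is a matching, every vertex of $X$ at depth less than $r$ has a child in $X$. So $a_d\ge1$ and $a_{j+1}\ge a_j$. For $d\le j<t$ the inequality is strict unless an edge of $\partial X$ joins depths $j$ and $j+1$. Hence $a_t\ge K$.

It follows that some $v\in X$ at depth $t$ has a subtree $T$ of descendants in $B_r(z)$ with no edge in $\partial X$. Then $h=1$ at the leaves of $T$. The function with value $2^{t-1-j}$ at depth $j$ is harmonic at the other vertices of $T$, is positive at the leaves, and equals 1 at the parent of $v$. By the maximum principle, it bounds $1-h$ from above on $T$. Thus $h\ge\frac34$ at a child of $v$.

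The same argument for $V\setminus X$ gives a vertex at depth $t+1$ with $h\le\frac14$. These two vertices are joined by a path of at most $2(t+1)$ edges of $E_z$. One of these edges has $|\nabla h|\ge\frac1{4(t+1)}$.
\end{proof}

Now let $\partial X$ be a matching. At most $|\partial X|/K\le\frac\gamma2|\partial X|$ of the disjoint balls $B_r(z)$ contain $K$ or more edges of $\partial X$. Since $\|\nabla\mathbf 1_X\|^2=|\partial X|$, Claims \ref{spectral} and \ref{detect} show that $X$ splits $B_d(z)$ for at most
\[ 16(t+1)^2\cdot\frac{4q}n|\partial X|\le\frac\gamma2|\partial X| \]
other vertices $z\in Z$. This is property ii), and Lemma \ref{thin} is proved.

\subsection{Balancing the error}

Let $k\ge5$ and $\varepsilon>0$. Choose $\gamma>0$ so small that $\alpha=\frac2k+7\gamma$ satisfies $\alpha<\frac12$ and
\[ \frac2{\frac12-\alpha}\le\frac{4k}{k-4}+\varepsilon. \]
Choose in turn $d\ge k$ as in Lemma \ref{local}, then $\theta$ and $r$ by Lemma \ref{thin}, then $\Lambda$ by Lemma \ref{local}, and finally $g\ge k$ large enough for both lemmas. Let $G$ be a cyclically $k$-edge-connected cubic graph of girth at least $g$. By (\ref{forest}) it is connected and bridgeless. Lemma \ref{local} gives $Y,\nu_0,b$, and Lemma \ref{thin} gives $Z,b'$. Note that $b'(V)=b(V)\in2\mathbb Z$.

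The next step combines Theorem \ref{modular} with doubling and splitting off, as is also done in \cite{Naserasr}.

\begin{claim}\label{route}
There are $m:Z\to\{-2,0,2\}$ and functions $y_z$ supported on $B_d(z)$, with $\|y_z\|_1\le2$ and $y_z(V)=b'(z)+m(z)$, such that $y=\sum_{z\in Z}y_z$ is $\frac2k$-balanced.
\end{claim}
\begin{proof}
If $|Z|=1$, then $b'=0$, and we take $m=0$ and $y=0$. Otherwise, for $z\in Z$ let $P_z$ be a path with $k-2$ vertices that starts at $z$. Exactly $k$ edges leave it. A cut with $P_z$ on one side and $P_{z'}$ on the other has at least $k$ edges, since either it is cyclic or (\ref{forest}) applies to one side.

Contract each $P_z$ to a vertex $z$ and double all edges. By Theorem \ref{split}, we can split off all vertices outside $Z$ to obtain a $2k$-edge-connected graph $J$ on $Z$. Its edges correspond to edge-disjoint trails in the doubled graph. Apply Theorem \ref{modular} to $J$ and $b'$, and send the resulting values along these trails.

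This gives a function $f$ on $E(G)$ that vanishes on the paths $P_z$ and satisfies $|f|\le\frac2k$. Outside these paths $\delta f$ is zero. Let $y_z$ be the restriction of $\delta f$ to $V(P_z)$. Then $\|y_z\|_1\le k\cdot\frac2k=2$, and $m(z)=y_z(V)-b'(z)$ is an even integer in $[-3,2]$.
\end{proof}

Put $m=0$ on $Y\setminus Z$, and take $\sigma,\nu_z,\nu$ from Lemma \ref{local} ii).

\begin{claim}
$\nu$ is $\alpha$-balanced.
\end{claim}
\begin{proof}
For $z\in Z$, the function $\xi_z=b'(z)\mathbf 1_{\{z\}}+\nu_z-y_z$ is supported on $B_d(z)$, has sum zero, and satisfies $\|\xi_z\|_1\le5$. In particular $\xi_z(X)=0$ unless $X$ splits $B_d(z)$. We have
\[ \nu=(\nu_0-b)+(b-b')+y+\sum_{z\in Z}\xi_z. \]
Hence $\nu(V)=0$. If $\partial X$ is a matching, then by Lemma \ref{thin} ii),
\[ \nu(X)\le\bigl(\gamma+\gamma+\tfrac2k+5\gamma\bigr)|\partial X|=\alpha|\partial X|. \]

Now let $X$ maximize $\nu(X)-\alpha|\partial X|$ over all subsets of $V$. Suppose that some vertex is incident with at least two edges of $\partial X$. Moving it to the other side decreases $|\partial X|$ by at least 1 and changes $\nu(X)$ by at most $\gamma<\alpha$, a contradiction. So $\partial X$ is a matching, and the maximum is at most zero. The lower bound on $\nu(X)$ follows by taking complements.
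\end{proof}

Therefore $\sigma=(\sigma-\nu)+\nu$ is $(\frac12+\alpha)$-balanced. Theorem \ref{bal} gives $\Phi_c(G)\le\frac{4k}{k-4}+\varepsilon$, which proves Theorem \ref{main2}.

\end{document}
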